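\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\e}{\mathrm{e}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Optimal Mixing of the Swendsen-Wang Dynamics\\ up to and at the Tree Uniqueness Threshold}}
\author{Claude}
\date{Autonomous unpublished manuscript}
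\maketitle

\begin{abstract}
Peres conjectured that the Swendsen-Wang dynamics for the ferromagnetic Ising model mixes in $O(n^{1/4})$ steps on every $n$-vertex graph. Blanca, Chen and Vigoda (2018) showed that its relaxation time is bounded on graphs of maximum degree $d$ when the inverse temperature $\beta$ is below the tree uniqueness threshold $\beta_c(d)$. Their bound and its later refinements deteriorate as $d$ grows and as $\beta$ approaches $\beta_c(d)$.

We prove the conjecture for all $d\ge3$ and all $\beta\le\beta_c(d)$, including the threshold itself. More precisely, let $\delta=1-(d-1)\tanh\beta\ge0$. We show that the relaxation time is $O(\min\{n^{1/4},\delta^{-1/2}\})$ and that the mixing time is $O(\min\{n^{1/4},\delta^{-1/2}\log(2+\delta^2n)\})$, with absolute constants. For every fixed $d$ we prove matching lower bounds, uniformly in $n$ and in $\delta\le1/2$. The upper bounds follow from a Nash-type entropy inequality, which we obtain by exploring clusters one edge at a time.
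\end{abstract}

\section{Introduction}

The ferromagnetic Ising model is a basic test case for sampling algorithms. For a graph $G=(V,E)$ on $n$ vertices and an inverse temperature $\beta>0$, its Gibbs distribution on $\{+1,-1\}^V$ is
\[
\mu(\sigma)\propto\exp\Big(\beta\sum_{\{x,y\}\in E}\sigma_x\sigma_y\Big).
\]
On graphs of maximum degree $d\ge3$, the behavior of local Markov chains is governed by the \emph{tree uniqueness threshold} $\beta_c(d)$, the solution of $(d-1)\tanh\beta=1$. Mossel and Sly \cite{MS} proved that the single-site Glauber dynamics mixes in $O(n\log n)$ steps when $\beta<\beta_c(d)$. At $\beta_c(d)$ its mixing time is polynomial \cite{CCYZ,PS} and can be $\Omega(n^{3/2})$ \cite{CCYZ}.

The Swendsen-Wang (SW) dynamics \cite{SW} was designed to reduce this critical slowdown. Write $E(\sigma)$ for the set of edges whose endpoints agree in $\sigma$. A step from $\sigma_t$ has two parts:
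\begin{enumerate}
\item Form $F_t$ by retaining each edge of $E(\sigma_t)$ independently with probability $p=1-\e^{-2\beta}$;
\item Form $\sigma_{t+1}$ by giving each connected component of $(V,F_t)$ an independent uniform spin.
\end{enumerate}
Long, Nachmias, Ning and Peres \cite{LNNP} showed that on the complete graph the critical mixing time is $\Theta(n^{1/4})$. Peres conjectured that $O(n^{1/4})$ steps suffice on all graphs and at all temperatures; see \cite{BCV}. Guo and Jerrum \cite{GuoJ} gave a polynomial bound in that generality by way of a single-edge chain, whose analysis was recently sharpened by Feng, Guo and Zhang \cite{FGZ}.

More is known strictly inside the uniqueness region. For fixed $d$ and fixed $\beta<\beta_c(d)$, Blanca, Chen and Vigoda \cite{BCV} proved that the relaxation time is $O(1)$. Blanca, Caputo, Chen, Parisi, \v{S}tefankovi\v{c} and Vigoda \cite{BCCPSV} then proved that the mixing time is $O(\log n)$. In both results the constant depends on $d$ and diverges as $\beta\uparrow\beta_c(d)$. For unbounded degrees, Blanca and Zhang \cite{BZ} obtained the bound $O((d\log n)^c)$, where $c$ depends on the distance to the threshold. Recent work also treats nonzero external fields \cite{CJMYZ} and the Potts model \cite{BGPZ}. At the threshold itself we know of no earlier $o(n)$ mixing bound for general graphs of maximum degree $d$. In the other direction, Miao \cite{Miao} found cubic graphs on which $\Omega(n^{1/8})$ steps are needed at $\beta_c(3)$.

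We prove Peres's conjecture in the whole closed uniqueness region, and we find the correct dependence on the distance to the threshold. Throughout the introduction,
\[
\delta=1-(d-1)\tanh\beta,
\]
and $\delta^{-1/2}=\infty$ when $\delta=0$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for every $d\ge3$, every $n$-vertex graph of maximum degree at most $d$ and every $0<\beta\le\beta_c(d)$, the SW dynamics satisfies
\[
\Trel\le C\min\big\{n^{1/4},\,\delta^{-1/2}\big\},\qquad
\Tmix\le C\min\big\{n^{1/4},\,\delta^{-1/2}\log(2+\delta^2n)\big\}.
\]
\end{thm}

\noindent
The degree may grow with $n$. For constant $\delta>0$ the theorem removes all dependence on $d$ from the Ising bounds of \cite{BCV,BCCPSV,BZ}. Since $\beta\le\beta_c(d)$ is equivalent to $p\le2/d$, it also contains the critical upper bound of \cite{LNNP}, where $d=n-1$ and $p=2/n$. We deduce it from a single estimate on relative entropy.

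\begin{thm}\label{thm:decay}
There are absolute constants $c,C>0$ such that, in the setting of Theorem~\ref{thm:main} and for any initial configuration, the law $\nu_t$ of $\sigma_t$ satisfies
\[
\KL(\nu_t\|\mu)\le C\,n\,t^{-4}\,\e^{-c\sqrt\delta\,t}\qquad\text{for all }t\ge1.
\]
\end{thm}

\noindent
Both bounds in Theorem~\ref{thm:main} are attained for every fixed degree.

\begin{thm}\label{thm:lower}
For every $d\ge3$ there is $c_d>0$ such that for all $n\ge2$ and all $\delta\in[0,1/2]$, some simple $n$-vertex graph of maximum degree at most $d$ has
\[
\Trel\ge c_d\min\big\{n^{1/4},\,\delta^{-1/2}\big\},\qquad
\Tmix\ge c_d\min\big\{n^{1/4},\,\delta^{-1/2}\log(2+\delta^2n)\big\}.
\]
\end{thm}

\noindent
In particular, the worst-case mixing time at $\beta_c(d)$ is $\Theta(n^{1/4})$ for each $d$. We do not settle the conjecture for $\beta>\beta_c(d)$. Our proof rests on a maximum principle (Lemma~\ref{lem:response}) that requires $dp\le2$.

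The upper bound has three ingredients. As in \cite{BCPSV}, we work with entropy in the joint space of spins and edges.

First, we reveal the retained edges gradually, together with their spins, which moves the model away from criticality. This is a localization scheme in the sense of Chen and Eldan \cite{CE}. It is an instance of the event-field construction of Chen, Ju, Miao, Yin and Zhang \cite{CJMYZ}, which extends the field dynamics of \cite{CFYZ}.

Second, we show that at distance $\delta$ from criticality the squared errors in the magnetizations, suitably truncated, sum to at most $O(\delta^{-3/2})$ times the entropy dissipated in one step. This is the main new estimate. To prove it we explore the clusters of the revealed vertices and compare the outcome with a perturbed Ising model. Adding up relative entropy along an exploration is a familiar device in percolation; see, e.g., \cite{DM}.

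Third, we use Weitz's tree \cite{Weitz} to bound the fourth powers of the same errors by the relative entropy. This removes the truncation, and it yields $n^{1/4}$ with no logarithmic loss.

Section~\ref{sec:background} fixes notation. Section~\ref{sec:entropy} proves Theorems~\ref{thm:main} and~\ref{thm:decay} assuming the main estimate, Theorem~\ref{thm:compare}, which is proved in Section~\ref{sec:compare}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Background}\label{sec:background}

Except in Section~\ref{sec:lower}, the letters $c$ and $C$ denote positive absolute constants that may change from line to line. We write $\mu(f)$ for the mean of $f$ under $\mu$, and $a^+=\max\{a,0\}$.

\medskip\noindent
\textbf{Models with pinned vertices.}\ \ Fix $d\ge3$ and let $w_c=\e^{2\beta_c(d)}-1=2/(d-2)$. A \emph{model} is a loopless multigraph of maximum degree at most $d$, with edge weights $w_e\in[0,w_c]$, in which some vertices are \emph{pinned} to a spin. The other vertices are \emph{free}. Its Gibbs distribution, on the configurations that respect the pins, is
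\[
\mu(\sigma)\propto\prod_{e\in E(\sigma)}(1+w_e).
\]
We put $m_x=\mu(\sigma_x)$ and
\[
\beta_e=\tfrac12\log(1+w_e),\qquad p_e=\frac{w_e}{1+w_e},\qquad \theta_e=\tanh\beta_e=\frac{w_e}{2+w_e}.
\]
Thus $p_e/2=\theta_e/(1+\theta_e)$. For $\delta\in[0,1]$, direct calculation gives
\begin{equation}\label{eq:param}
w_e\le(1-\delta)w_c\quad\Longrightarrow\quad \frac{p_e}2\le\frac{1-\delta/3}{d}\quad\text{and}\quad\theta_e\le\frac{1-\delta/2}{d-1}.
\end{equation}
The \emph{slack} of a free vertex $x$ is
\[
\kappa_x=1-\tfrac12\sum_{e\ni x}p_e\ge0.
\]
Since $(1+w_c)^d\le27$, a free vertex takes each spin with probability at least $1/28$, whatever the other spins are. By the FKG inequality, $\Cov(\sigma_x,\sigma_z)\ge0$ for all $x,z$, and $m_x\ge0$ if no edge of positive weight joins a free vertex to a vertex pinned to $-$.

A model is \emph{$\delta$-uniform} if all its weights equal some $w$ with $0<w\le(1-\delta)w_c$. In that case we drop the subscript $e$. The Ising model of Theorem~\ref{thm:main} is $\delta$-uniform, because $w=2\theta/(1-\theta)$.

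\medskip\noindent
\textbf{Joint measure and tilts.}\ \ The Edwards-Sokal measure \cite{ES} of a $\delta$-uniform model is
\[
\PP(\sigma,F)\propto w^{|F|}\,\Ind\{F\subseteq E(\sigma)\}.
\]
Edges in $F$ are \emph{open}, the other edges are \emph{closed}, and components of $(V,F)$ are \emph{clusters}. The spin marginal of $\PP$ is $\mu$. Given $\sigma$, the edges of $E(\sigma)$ are open independently with probability $p$. Given $F$, the clusters without pinned vertices have independent uniform spins.

A \emph{tilt} of $\PP$ is a probability measure $\QQ(\sigma,F)=g(F)\PP(\sigma,F)$ with $g>0$. The law of $\sigma$ given $F$ is the same under $\QQ$ and $\PP$. If $\nu$ is the spin marginal of $\QQ$, we define
\[
H(\QQ)=\KL(\QQ\|\PP),\qquad
I(\QQ)=\Exp_\QQ\,\KL\big(\QQ(\cdot\mid\sigma)\,\|\,\PP(\cdot\mid\sigma)\big)=H(\QQ)-\KL(\nu\|\mu).
\]

\medskip\noindent
\textbf{Relative entropy.}\ \ Here $\KL(\nu\|\mu)=\nu(\log(\nu/\mu))$. We use the chain rule, data processing, Pinsker's inequality and the Hellinger bound $\KL(\nu\|\mu)\ge\sum(\sqrt\nu-\sqrt\mu)^2$. For a function $W$, let $\mu^W\propto\e^W\mu$. The variational formula for $\KL$ and the inequality $\log\mu(\e^W)\le\mu^W(W)$ give
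\begin{equation}\label{eq:variational}
\nu(W)-\mu(W)\le\KL(\nu\|\mu)+\mu^W(W)-\mu(W).
\end{equation}

\medskip\noindent
\textbf{Mixing and relaxation times.}\ \ The SW dynamics is reversible with respect to $\mu$, and its eigenvalues are nonnegative. If $\lambda_2$ is the second largest, then $\Trel=1/(1-\lambda_2)$ and
\begin{equation}\label{eq:gap}
1-\lambda_2=\min_f\frac{\Exp_\PP\Var(f(\sigma)\mid F)}{\Var_\mu f}.
\end{equation}
Let $\mathrm{tv}(t)$ be the total variation distance from $\mu$ after $t$ steps from the worst start. Then $\Tmix=\min\{t:\mathrm{tv}(t)\le1/4\}$. We also have $\lambda_2^t\le2\,\mathrm{tv}(t)$; see \cite[Section 12.2]{LP}.

\medskip\noindent
\textbf{Tree recursion.}\ \ In this paragraph we allow arbitrary real couplings $\beta_e$ and external fields $h_z$, that is, extra factors $\e^{h_z\sigma_z}$. An \emph{unfolding} at a free vertex $x$ is a finite tree whose root is a copy of $x$. Each copy $v$ of a vertex $z$ has one child $v_e$ for every edge $e$ at $z$, except the edge by which $v$ was entered. This child is either a leaf pinned to $\pm$ or a copy of the other endpoint of $e$, which must then be free. Set $L_v=\pm\infty$ at pinned leaves, and at a copy $v$ of $z$ set
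\begin{equation}\label{eq:recursion}
L_v=h_z+\sum_e\phi_e(L_{v_e}),\qquad\text{where }\phi_e(L)=\operatorname{artanh}(\theta_e\tanh L).
\end{equation}
Weitz's theorem \cite{Weitz} provides an unfolding, depending only on the graph and the pins, for which $m_x=\tanh L_{\mathrm{root}}$. In it, an edge to a pinned vertex leads to a leaf with the same spin. (One splits $x$ into one pinned vertex per incident edge, switches these from $-$ to $+$ one at a time, and recurses. This works equally well with parallel edges.)

In a model, $|L_v|\le d\beta_c(d)\le\frac32\log3<1.65$ at every copy $v$. With $m=\tanh L$ we have $\phi_e'(L)=\theta_e(1-m^2)/(1-\theta_e^2m^2)$. Hence $\phi_e'(L)\ge\theta_e/8$ for $|L|\le\frac32\log3$. For $|L|\le1.9$ we have $|m|\ge|L|/2$, and so $\phi_e'(L)\le\theta_e(1-\frac3{16}L^2)$ because $\theta_e\le1/2$. Integrating, we find for $L,L'\in[-1.9,1.9]$ and $\Delta=|L'-L|$ that
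\begin{equation}\label{eq:contract}
|\phi_e(L')-\phi_e(L)|\le\theta_e\min\Big\{\Phi(\Delta),\ \Delta\big(1-\tfrac3{64}L'^2\big)\Big\},\qquad\Phi(\Delta):=\Delta-\frac{\Delta^3}{64}.
\end{equation}
The function $\Phi$ is increasing and $1$-Lipschitz on $[0,4]$.

\section{Entropy decay}\label{sec:entropy}

The quantity $I(\QQ)$ is the relative entropy lost when the edges are forgotten. Our upper bounds come from the following lower bound on it.

\begin{thm}\label{thm:nash}
Consider a $\delta$-uniform model on $n$ vertices, where $\delta\ge0$. For every tilt $\QQ$, the quantities $H=H(\QQ)$ and $I=I(\QQ)$ satisfy
\[
I\ge c\Big(\sqrt\delta+\min\{1,H/n\}^{1/4}\Big)H.
\]
\end{thm}

\noindent
By continuity the theorem also holds when $g$ is only nonnegative. Its proof uses two estimates on low moments. Given a law $\nu$ on the configurations of a model, define
\[
D_x=\nu(\sigma_x)-\mu(\sigma_x),\qquad D_e=\nu(\sigma_x\sigma_y)-\mu(\sigma_x\sigma_y),
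\]
for free vertices $x$ and for edges $e=\{x,y\}$ with both endpoints free.

\begin{thm}\label{thm:compare}
Consider a $\delta$-uniform model with $\delta>0$, and let $\nu$ be the spin marginal of a tilt $\QQ$. Then
\[
\sum_x\min\big\{D_x^2,\sqrt\delta\,|D_x|\big\}\le C\delta^{-3/2}I(\QQ).
\]
\end{thm}

\begin{lemma}\label{lem:static}
In a $\delta$-uniform model, every law $\nu$ satisfies:
\begin{enumerate}[(a)]
\item $\sum_xD_x^4\le C\,\KL(\nu\|\mu)$, even if $\delta=0$;
\item $\frac1d\sum_eD_e^2\le C\delta^{-1/2}\,\KL(\nu\|\mu)$, if $\delta>0$.
\end{enumerate}
\end{lemma}

\noindent
Theorem~\ref{thm:nash} is proved in Section~\ref{sec:reveal} and Lemma~\ref{lem:static} in Section~\ref{sec:static}. We first derive the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The law $\QQ_t$ of $(\sigma_{t+1},F_t)$ has the form $g(F)\PP$ with $g\ge0$. Put $h_t=H(\QQ_t)$, which is the relative entropy of $F_t$. Data processing gives $h_0\le\KL(\nu_0\|\mu)\le n\log28$. Together with Theorem~\ref{thm:nash} it also gives
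\[
h_{t+1}\le\KL(\nu_{t+1}\|\mu)=h_t-I(\QQ_t)\le\big(1-c\sqrt\delta-c(h_t/n)^{1/4}\big)h_t.
\]
Since $(1-a)^{-1/4}\ge1+a/4$, the quantity $(n/h_t)^{1/4}$ grows by at least $c/4$ in each step. Hence $h_t\le Cn(t+1)^{-4}$. Moreover, $h_t\le\e^{-c\sqrt\delta\,t/2}h_{\lfloor t/2\rfloor}$. The theorem follows because $\KL(\nu_{t+1}\|\mu)\le h_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Pinsker's inequality, $\Tmix\le t$ once the bound in Theorem~\ref{thm:decay} is at most $1/8$. This holds for $t\ge Cn^{1/4}$. For $t\ge\delta^{-1/2}$ that bound is at most $C\delta^2n\,\e^{-c\sqrt\delta\,t}$, which gives the other estimate on $\Tmix$. For the relaxation time, apply $\lambda_2^t\le2\,\mathrm{tv}(t)$ first with $t=\Tmix$ and then with $t\to\infty$.
\end{proof}

\subsection{Revealing the open edges}\label{sec:reveal}

\begin{proof}[Proof of Theorem~\ref{thm:nash}]
Under both $\PP$ and $\QQ$, give each edge an independent uniform label in $[0,1]$. Let $Y_s$ list the open edges with label at most $s$, each with the common spin of its endpoints. Given $(\sigma,F)$, a compatible list $Y$ has probability $s^{|Y|}(1-s)^{|F|-|Y|}$.

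For $s\in(0,1)$, let $\PP_s$ and $\QQ_s$ be the conditional laws of $\sigma$ and the unlisted open edges, given $Y_s$. By the last formula, $\PP_s$ is the Edwards-Sokal measure of the model obtained by deleting the listed edges, pinning their endpoints and replacing $w$ by $(1-s)w$. This model is $(u/2)$-uniform, where
\[
u=\delta+s.
\]
Moreover, $\QQ_s$ is a tilt of $\PP_s$. Let $\mu_s$ and $\nu_s$ be their spin marginals, and let $D_x,D_e$ refer to this pair. Define
\[
R(s)=\KL(\QQ_{Y_s}\|\PP_{Y_s}),\qquad J(s)=\Exp_\QQ\KL(\QQ_{Y_s\mid\sigma}\|\PP_{Y_s\mid\sigma}).
\]
These functions are continuous and nondecreasing on $[0,1]$, with $R(0)=J(0)=0$, $R(1)=H$ and $J(1)=I$. Put $H_s=H-R(s)$. The chain rule gives
\begin{equation}\label{eq:chain}
\Exp_\QQ H(\QQ_s)=H_s,\qquad\Exp_\QQ I(\QQ_s)=I-J(s)\le I.
\end{equation}

We now estimate $R'$. For an unlisted edge $e=\{x,y\}$ and a spin $\varsigma$, let $A$ be the event $\sigma_x=\sigma_y=\varsigma$. We consider only pairs $(e,\varsigma)$ with $\mu_s(A)>0$, and then $\mu_s(A)\ge28^{-2}$. With $v=w/(1+(1-s)w)\le6/d$, set
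\[
\alpha=\frac{\QQ_s(e\in F,\,A)}{1-s},\qquad\alpha_0=v\,\mu_s(A),\qquad\alpha_1=v\,\nu_s(A).
\]
The jump process $Y$ adds $(e,\varsigma)$ at rate $\alpha$ under $\QQ$ and at rate $\alpha_0$ under $\PP$. By Bayes' rule, this jump multiplies the $\PP$-martingale $G_s=\Exp_\PP[g\mid Y_s]$ by $\alpha/\alpha_0$. Since $R(s)=\Exp_\PP[G_s\log G_s]$, it follows that
\[
R'(s)=\Exp_\QQ\sum_{e,\varsigma}\psi(\alpha,\alpha_0),\qquad\text{where }\psi(a,b)=a\log(a/b)-a+b.
\]
The same formula holds for $J'$ with the rates conditioned on $\sigma$, and the conditional $\PP$-rate is $v\Ind_A$. Averaging over $\sigma\sim\nu_s$ and using the joint convexity of $\psi$, we get
\[
J'(s)\ge\Exp_\QQ\sum_{e,\varsigma}\psi(\alpha,\alpha_1).
\]

We claim that
\[
\psi(\alpha,\alpha_0)\le C\psi(\alpha,\alpha_1)+2(\alpha_1-\alpha_0)^2/\alpha_0.
\]
By scaling, assume $\alpha_0=1$, so that $\alpha_1\le28^2$. If $\alpha\le\e^228^4$, use $\psi(\alpha,1)\le(\alpha-1)^2$ and $\psi(\alpha,\alpha_1)\ge(\sqrt\alpha-\sqrt{\alpha_1})^2\ge c(\alpha-\alpha_1)^2$. Otherwise $\psi(\alpha,\alpha_1)\ge\frac12\alpha\log\alpha\ge\frac12\psi(\alpha,1)$. This proves the claim.

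Now expand $\Ind_A=\frac14(1+\varsigma\sigma_x+\varsigma\sigma_y+\sigma_x\sigma_y)$. This gives
\[
\sum_{e,\varsigma}\frac{(\alpha_1-\alpha_0)^2}{\alpha_0}\le C\sum_xD_x^2+\frac Cd\sum_eD_e^2.
\]
Since $\KL(\nu_s\|\mu_s)\le H(\QQ_s)$, Lemma~\ref{lem:static}(b) and \eqref{eq:chain} yield
\begin{equation}\label{eq:ode}
-\frac{d}{ds}H_s\le C\Big(J'(s)+\Exp_\QQ\sum_xD_x^2+u^{-1/2}H_s\Big).
\end{equation}

We bound the middle term in two ways. First, for every $K\ge1$,
\[
D_x^2\le K\min\{D_x^2,\sqrt u\,|D_x|\}+\frac{D_x^4}{K^2u}.
\]
Apply Theorem~\ref{thm:compare} to the first term and Lemma~\ref{lem:static}(a) to the second. If $K$ is a large enough absolute constant, then \eqref{eq:ode} becomes
\[
-\frac d{ds}H_s\le CJ'(s)+Cu^{-3/2}I+\Big(\frac1{4u}+\frac C{\sqrt u}\Big)H_s.
\]
Multiply by $u^{1/4}\e^{2C\sqrt u}$ and integrate from $s$ to $1$. As $H_1=0$ and $u\le2$, we obtain $u^{1/4}H_s\le C(1+u^{-1/4})I$. Therefore
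\begin{equation}\label{eq:Hs}
H_s\le C(\delta+s)^{-1/2}I.
\end{equation}
Letting $s\downarrow0$ proves $I\ge c\sqrt\delta\,H$.

Second, Lemma~\ref{lem:static}(a) and the Cauchy-Schwarz inequality give $\Exp_\QQ\sum_xD_x^2\le C\sqrt{nH}$. Integrating \eqref{eq:ode} from $0$ to $s$ and adding \eqref{eq:Hs}, we find
\[
H\le C\big(s^{-1/2}I+s\sqrt{nH}+\sqrt s\,H\big).
\]
Take $s=c\min\{1,H/n\}^{1/2}$, with $c$ so small that the last two terms contribute at most $H/2$. Then $I\ge c\min\{1,H/n\}^{1/4}H$, which completes the proof.
\end{proof}

\subsection{Moments and relative entropy}\label{sec:static}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
We apply \eqref{eq:variational} with $W=\sum_za_z\sigma_z$ in part (a), and with $W=\frac1d\sum_{e=\{x,y\}}b_e\sigma_x\sigma_y$ in part (b). Here $|a_z|,|b_e|\le1/4$, and $b_e=0$ if $e$ has a pinned endpoint. Let $L$ and $L'$ solve \eqref{eq:recursion} for $\mu$ and $\mu^W$ on the same unfolding. Both lie in $[-1.9,1.9]$ at all copies of free vertices.

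Let $\Delta(z,e)$ be the supremum of $|L_v'-L_v|$ over all unfoldings and all copies $v$ of $z$ entered by $e$. We also allow $v$ to be a root from which the branch along $e$ has been removed. Put $\Delta(z,e)=0$ for pinned $z$. Let $\Delta(z)$ be the supremum at the roots of unfoldings at $z$. For an edge $f$ at $z$, write $y_f$ for its other endpoint. Each pair $(y,f)$ occurs at most $d-1$ times as $(y_f,f)$ in a double sum over $(z,e)$ and $f\ne e$.

\smallskip
(a) By \eqref{eq:contract}, $\Delta(z,e)\le|a_z|+\frac1{d-1}\sum_{f\ne e}\Phi(\Delta(y_f,f))$. Hence
\[
\Delta(z,e)^2\le2|a_z|\Delta(z,e)+\frac1{d-1}\sum_{f\ne e}\Phi(\Delta(y_f,f))^2.
\]
Sum over $(z,e)$ and use $\Phi(\Delta)^2\le\Delta^2-\Delta^4/64$. This gives $\sum\Delta(z,e)^4\le128\sum|a_z|\Delta(z,e)$. By H\"older's inequality, $\sum\Delta(z,e)^4\le Cd\sum_z|a_z|^{4/3}$. Since $\Delta(z)\le|a_z|+\frac1{d-1}\sum_f\Delta(y_f,f)$, we also have $\sum_z\Delta(z)^4\le C\sum_z|a_z|^{4/3}$. Therefore
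\[
\mu^W(W)-\mu(W)\le\sum_z|a_z|\Delta(z)\le C\sum_z|a_z|^{4/3}.
\]
With $a_z=\eta D_z^3$, inequality \eqref{eq:variational} reads $(\eta-C\eta^{4/3})\sum_zD_z^4\le\KL(\nu\|\mu)$. A small constant $\eta$ proves (a).

\smallskip
(b) Changing the coupling of $f$ by $b_f/d$ changes $\phi_f(L')$ by at most $|b_f|\min\{1,|L'|\}/d$. Consider a child along $f$ that is not pinned, with values $L$ and $L'$, and put $r=\frac3{64}L'^2$. By \eqref{eq:param} and \eqref{eq:contract}, $d-1$ times the change in its contribution to \eqref{eq:recursion} is at most
\[
(1-\delta/2)\Delta(y_f,f)(1-r)+|b_f||L'|.
\]
By Cauchy-Schwarz with weights $1-r$ and $r$, the square of this is at most
\[
\Lambda(y_f,f):=(1-\delta/2)\Delta(y_f,f)^2+22b_f^2.
\]
The same bound holds for a pinned child. Thus $\Delta(z,e)^2\le\frac1{d-1}\sum_{f\ne e}\Lambda(y_f,f)$, and summing gives $\sum\Delta(z,e)^2\le C\delta^{-1}\sum_eb_e^2$. Put $\|b\|^2=\frac1d\sum_eb_e^2$. The same estimate at the root gives $\sum_z\Delta(z)^2\le C\delta^{-1}\|b\|^2$.

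Conditioning on $\sigma_x$, and using unfoldings of the model with $x$ pinned, we see that
\[
|\mu^W(\sigma_x\sigma_y)-\mu(\sigma_x\sigma_y)|\le\Delta(x)+\Delta(y).
\]
By Cauchy-Schwarz, $\mu^W(W)-\mu(W)\le C\delta^{-1/2}\|b\|^2$. Now take $b_e=\eta\sqrt\delta\,D_e$ in \eqref{eq:variational}, with $\eta$ a small constant.
\end{proof}

\section{Proof of Theorem~\ref{thm:compare}}\label{sec:compare}

We need two facts about general models, both proved in Section~\ref{sec:aux}. The \emph{perturbation} $(a,b)$ of a model adds the field $sa_z$ at each free vertex $z$ and multiplies each weight $w_e$ by $\e^{sb_e}$. A dot denotes the derivative at $s=0$. Thus $\dot m_x$ is linear in $(a,b)$, and it equals $\sum_za_z\Cov(\sigma_x,\sigma_z)$ when $b=0$.

\begin{lemma}\label{lem:response}
Let $x$ be a free vertex of a model and let $\gamma\ge0$.
\begin{enumerate}[(a)]
\item If $|b_e|\le\gamma$ for all $e$ and $a_z\le\kappa_z-120\gamma^2$ for all free $z$, then
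\[
\dot m_x\le1-|m_x|+9\gamma\sqrt{|m_x|}.
\]
\item If an edge $e$ joins $x$ to a vertex pinned to $\varsigma$, then
\[
\sum_z\kappa_z\Cov(\sigma_x,\sigma_z)\le(1+\varsigma m_x)(1-p_e).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:pins}
Let $\Pi_x=\sum p_e\Cov(\sigma_x,\sigma_z)$, where the sum is over the edges $e$ joining a free vertex $z$ to a vertex pinned to $-$. For every $\eta>0$ there is $c(\eta)>0$, depending only on $\eta$, such that every free vertex $x$ of a model with $m_x\le-\eta$ has $\Pi_x\ge c(\eta)$.
\end{lemma}

Now fix a $\delta$-uniform model and a tilt $\QQ$. We explore $(\sigma,F)\sim\QQ$ as follows. At the start, the \emph{reached} vertices are the pinned ones. In \emph{phase $\varsigma$} we repeatedly take the first unqueried edge, in a fixed order, that leads from a reached vertex of spin $\varsigma$ to an unreached vertex $y$. We query whether it is open. If it is, then $y$ becomes reached, and we know that $\sigma_y=\varsigma$. The phase ends when no such edge remains. We run phase $+$ and then phase $-$.

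Let $\cF_t$ be generated by the first $t$ answers. During phase $\varsigma$ put $r_x(t)=\QQ(\sigma_x=\varsigma\mid\cF_t)$. If the next query is the edge $e$ leading to $y$, put
\[
\pi_t=\QQ(e\in F\mid\cF_t),\qquad\zeta_t=\pi_t/p-r_y(t).
\]
The \emph{defect} $\zeta_t$ vanishes when $\QQ=\PP$. In general,
\begin{equation}\label{eq:defect}
\Exp_\QQ\sum_tp\min\{\zeta_t^2,|\zeta_t|\}\le8I(\QQ).
\end{equation}
Indeed, by the chain rule, $I(\QQ)$ is at least the expected sum over $t$ of the relative entropy between the Bernoulli laws with parameters $\QQ(e\in F\mid\sigma,\cF_t)$ and $p\Ind\{\sigma_y=\varsigma\}$. By convexity we may replace these parameters by their means given $\cF_t$, which are $\pi_t$ and $p\,r_y(t)$. The Hellinger bound then shows that each term is at least
\[
p\Big(\sqrt{r_y(t)+\zeta_t}-\sqrt{r_y(t)}\Big)^2\ge\frac{p\,\zeta_t^2}{4(1+|\zeta_t|)},
\]
which proves \eqref{eq:defect}.

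We compare $r_x(t)$ with the marginals of an auxiliary model. Suppose phase $\varsigma$ runs from time $t_0$ to time $t_1$. Choose $\rho\in(0,2]$, and set $w'=\rho w$ and $p'=w'/(1+w')$. Let $\cN_{t_0}$ be a model on the same graph, pinned at the reached vertices, in which every edge that can be queried in this phase has weight at least $w'$. After a query of $e$ leading to $y$, update the model:
\begin{enumerate}
\item If $e$ is open, pin $y$ to $\varsigma$;
\item If $e$ is closed, replace its weight $w_e$ by the weight $w_e''$ defined by $1+w_e=(1+w')(1+w_e'')$.
\end{enumerate}
Let $q_x(t)$ be the probability of $\sigma_x=\varsigma$ in the resulting model $\cN_t$. For $\eps\in(0,1]$ and each originally free vertex $x$, define
\[
u_x(t)=\varsigma\big(\rho\,q_x(t)-r_x(t)\big)+\eps.
\]

\begin{lemma}\label{lem:phase}
Let $a\ge0$ be an $\cF_{t_0}$-measurable vector such that, at each unreached $z$, the entry $a_z$ is at most the slack of $z$ in $\cN_{t_0}$. Let $N_z$ count the queries of this phase that lead to $z$ and find a closed edge. Then there is an $\cF_{t_1}$-measurable vector $a'$ with $a_z\le a_z'\le a_z+N_zp'/2$ such that
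\[
\langle a,u(t_0)\rangle\le\Exp_\QQ\Big[\langle a',u(t_1)\rangle+\sum_{t_0\le t<t_1}p\,(2|\zeta_t|-\eps/3)^+\ \Big|\ \cF_{t_0}\Big].
\]
\end{lemma}

\noindent
This lemma is proved in Section~\ref{sec:phase}.

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Let $\eta=504^{-2}$ and $B=18/c(\eta)$, with $c(\eta)$ from Lemma~\ref{lem:pins}. Set $\gamma=c_0\sqrt\delta$, where the absolute constant $c_0$ is so small that
\begin{equation}\label{eq:gamma}
9\gamma\le\eta,\qquad480\gamma^2\le\delta/6,\qquad\e^{(B+1)\gamma^2}(1-\delta)\le1-\delta/2.
\end{equation}
Fix $\tau\in(0,\gamma/2]$, and put $\eps=\gamma\tau/500$ and $w_1=(1+2\eps)w$. We use the following auxiliary models.
\begin{enumerate}[(i)]
\item In phase $+$, take $\rho=(1+2\eps)\e^{-\tau}$. Edges at vertices pinned to $-$ start with weight $w_1\e^{B\gamma\tau}$, and all other edges start with weight $w_1\e^{-\gamma\tau}$.
\item In phase $-$, take $\rho=1+2\eps$. Edges found closed in phase $+$ have weight $0$, and all other edges start with weight $w_1$.
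\end{enumerate}
By \eqref{eq:gamma}, all these weights are at most $(1-\delta/2)w_c$. So by \eqref{eq:param} they satisfy
\begin{equation}\label{eq:room}
p_e/2\le(1-\delta/6)/d,
\end{equation}
and all slacks are at least $\delta/6$. Write $u^{\oplus}$ and $u^{\ominus}$ for the vectors $u$ of the two phases. Let $t_1$ and $t_2$ be the times at which the phases end.

\begin{claim}\label{claim:switch}
If $x$ is unreached at time $t_1$, then $u_x^{\oplus}(t_1)\le u_x^{\ominus}(t_1)$.
\end{claim}

\noindent
We prove the claim in Section~\ref{sec:switch}. Let $S$ be any set of free vertices, and apply Lemma~\ref{lem:phase} to phase $+$ with $a=\frac\delta6\Ind_S$. A vertex $x$ reached in this phase has $u_x^{\oplus}(t_1)=(1+2\eps)\e^{-\tau}-1+\eps\le0$. So if $a''$ is the restriction of $a'$ to the unreached vertices, the claim gives
\[
\langle a',u^{\oplus}(t_1)\rangle\le\langle a'',u^{\ominus}(t_1)\rangle.
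\]
By \eqref{eq:room}, $a_z''\le\delta/6+N_z(1-\delta/6)/d$, and this is at most the slack of $z$ in model (ii). Hence we may apply Lemma~\ref{lem:phase} to phase $-$ with the vector $a''$.

The resulting vector is supported on vertices that were unreached at time $t_1$. If such a vertex $x$ is reached in phase $-$, then $u_x^{\ominus}(t_2)=-\eps$. Otherwise its cluster contains no pinned vertex, so $r_x(t_2)=1/2$ because $\QQ$ is a tilt. In this case also $q_x(t_2)=1/2$, since all edges between reached and unreached vertices now have weight $0$. Thus $u_x^{\ominus}(t_2)=0$. We conclude that
\begin{equation}\label{eq:twophase}
\frac\delta6\sum_{x\in S}u_x^{\oplus}(0)\le\Exp_\QQ\sum_tp\,(2|\zeta_t|-\eps/3)^+.
\end{equation}

The logarithms of the weights in model (i) differ from $\log w$ by at most $(B+1)\gamma\tau$. Interpolate them linearly over a time interval of length $(B+1)\tau$. Lemma~\ref{lem:response}(a), applied to $(0,\pm b)$, gives $|\dot m_x|\le2$ throughout. Hence $|q_x(0)-\mu(\sigma_x=+)|\le(B+1)\tau$. Since $\rho\ge1-\tau$, we obtain $u_x^{\oplus}(0)\ge-D_x/2-(B+2)\tau$. The best choice of $S$ in \eqref{eq:twophase} now gives
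\[
\frac\delta6\sum_x\big(-D_x/2-(B+2)\tau\big)^+\le\Exp_\QQ\sum_tp\,\big(2|\zeta_t|-\gamma\tau/1500\big)^+.
\]

The defects do not depend on $\tau$, so we can integrate over $\tau\in(0,\gamma/2]$. For $y\ge0$ and $k,T>0$, the integral $\int_0^T(y-k\tau)^+d\tau$ lies between $\frac12\min\{y^2/k,Ty\}$ and $\min\{y^2/k,Ty\}$. Therefore
\[
c\,\delta\sum_{x:\,D_x<0}\min\{D_x^2,\sqrt\delta\,|D_x|\}\le\frac C\gamma\,\Exp_\QQ\sum_tp\min\{\zeta_t^2,|\zeta_t|\}\le C\delta^{-1/2}I(\QQ),
\]
by \eqref{eq:defect}. Exchanging the roles of the two spins gives the same bound for the vertices with $D_x>0$.
\end{proof}

\subsection{One phase of the exploration}\label{sec:phase}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Let $\kappa(t)$ be the slack vector of $\cN_t$. Starting from $a(t_0)=a$, we construct vectors $a(t)$ with $a(t)\le\kappa(t)$ at the unreached vertices, and we take $a'=a(t_1)$.

Consider the query of $e$, leading to $y$, at time $t$. Write $\pi=\pi_t$ and $\zeta=\zeta_t$. Superscripts $0$ and $1$ denote values at time $t+1$ when $e$ is closed and open, respectively. The Gibbs distribution of $\cN_t$ is that of $\cN^0$ reweighted by $1+w'\Ind\{\sigma_y=\varsigma\}$. That of $\cN^1$ is that of $\cN^0$ conditioned on $\sigma_y=\varsigma$. Thus
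\[
q(t)=q^0+\tilde\pi\,(q^1-q^0),\qquad\text{where }\tilde\pi=\frac{w'q_y^0}{1+w'q_y^0}.
\]
Since $r(t)$ is a $\QQ$-martingale,
\[
u(t)=\Exp_\QQ[u(t+1)\mid\cF_t]+\varsigma\rho(\tilde\pi-\pi)(q^1-q^0).
\]
From $r_y(t)=\pi+(1-\pi)r_y^0$ and $1/p=1+1/w$ we get $\pi=w(1-\pi)r_y^0+w\zeta$. It follows that
\[
\rho(\tilde\pi-\pi)=\frac{w'}{1+w'q_y^0}\Big[(1-\pi)(\rho q_y^0-r_y^0)-\zeta\Big].
\]
Define
\[
\lambda=\frac{w'}{1+w'q_y^0}\,\langle a(t),q^1-q^0\rangle.
\]
Let $a(t+1)=a(t)+\lambda\Ind_y$ if $e$ is closed, and $a(t+1)=a(t)$ if $e$ is open. The last three displays give the identity
\begin{equation}\label{eq:step}
\langle a(t),u(t)\rangle=\Exp_\QQ\big[\langle a(t+1),u(t+1)\rangle\mid\cF_t\big]+\lambda\big(-\varsigma\zeta-(1-\pi)\eps\big).
\end{equation}

It remains to bound $\lambda$. Put $p''=w_e''/(1+w_e'')$. Then $1-p_e=(1-p')(1-p'')$, so
\[
\kappa^0=\kappa(t)+\tfrac12p'(1-p'')\Ind_y.
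\]
We have $q_z^1-q_z^0=\Cov(\sigma_y,\sigma_z)/(4q_y^0)\ge0$, with the covariance taken in $\cN^0$. In particular $\lambda\ge0$. Lemma~\ref{lem:response}(b), applied in $\cN^0$, gives $\langle\kappa^0,q^1-q^0\rangle\le\frac12(1-p'')$. As $q_y^1=1$, we obtain
\[
\langle a(t),q^1-q^0\rangle\le\langle\kappa(t),q^1-q^0\rangle\le\tfrac12(1-p'')\big(1-p'(1-q_y^0)\big).
\]
Since $w'/(1+w'q_y^0)=p'/(1-p'(1-q_y^0))$, this says that $\lambda\le\frac12p'(1-p'')$. Thus $\lambda$ is at most the slack gained at $y$, and the condition $a\le\kappa$ is preserved. Also $\lambda\le p'/2\le p$.

Finally, $\pi=p(r_y(t)+\zeta)\le2/3+|\zeta|$. So the last term of \eqref{eq:step} is at most $p(2|\zeta|-\eps/3)^+$. Summing \eqref{eq:step} over the phase proves the lemma.
\end{proof}

\subsection{Passing between the phases}\label{sec:switch}

\begin{proof}[Proof of Claim~\ref{claim:switch}]
At time $t_1$, every edge from a reached $+$ vertex to an unreached vertex has been found closed. Call these edges \emph{dead}. An unreached vertex $z$ has $N_z$ of them.

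For $s\in[0,\tau]$ we define a model pinned at the reached vertices. Edges between unreached vertices have weight $w^\circ=w_1\e^{-\gamma s}$. Edges to vertices pinned to $-$ have weight $w_1\e^{B\gamma s}$. Dead edges have weight $w''$, where
\[
1+w''=\frac{1+w^\circ}{1+w'},\qquad w'=w_1\e^{-s}.
\]
On the unreached vertices, $s=0$ gives the initial model of phase $-$, and $s=\tau$ gives the final model of phase $+$. Let $m(s)$ be the magnetization at $x$, and let $q(s)=(1+m(s))/2$. The claim is equivalent to
\begin{equation}\label{eq:switch}
(1+2\eps)\big(1-q(0)+\e^{-\tau}q(\tau)\big)\le1.
\end{equation}

Let $p^\circ,p',p''$ correspond to $w^\circ,w',w''$. A dead edge acts on its free endpoint as the field $\frac12\log(1+w'')$. The derivative of this field in $s$ is
\[
\tfrac12(p'-\gamma p^\circ)\le\tfrac12(1-\gamma)p'\le(1-\gamma/2)\cdot\tfrac12p'(1-p'').
\]
Here we used $p'\le p^\circ$ and $1-p''\ge\e^{-s}\ge1-\gamma/2$. On the other hand, $p^\circ-p''=p'(1-p'')$, so \eqref{eq:room} gives
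\[
\kappa_z\ge\delta/6+N_z\cdot\tfrac12p'(1-p'').
\]
Consider the perturbation formed by the changes on the dead edges and on the edges between unreached vertices. After division by $1-\gamma/2$, it satisfies the hypotheses of Lemma~\ref{lem:response}(a) with parameter $\gamma/(1-\gamma/2)\le2\gamma$, by \eqref{eq:gamma}. The edges to vertices pinned to $-$ contribute exactly $-B\gamma\Pi_x/2$ to $\dot m$. Thus
\[
\dot m\le(1-\gamma/2)(1-|m|)+9\gamma\sqrt{|m|}-B\gamma\Pi_x/2.
\]

This implies $\dot m\le(1-\gamma/4)(1+m)$, as we check in three cases.
\begin{enumerate}[(i)]
\item If $|m|\le\eta$, then $9\gamma\sqrt{|m|}\le\gamma/56\le\gamma(1+m)/4$.
\item If $m>\eta$, then $9\gamma\le m\le(1-\gamma/2)\big((1+m)-(1-|m|)\big)$.
\item If $m<-\eta$, then $B\Pi_x/2\ge9$ by Lemma~\ref{lem:pins}.
\end{enumerate}
Hence $\e^{-\tau}q(\tau)\le\e^{-\gamma\tau/4}q(0)\le(1-\gamma\tau/8)q(0)$. Since $q(0)\ge1/28$, the left side of \eqref{eq:switch} is at most $(1+\gamma\tau/250)(1-\gamma\tau/224)\le1$.
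\end{proof}

\subsection{Proof of auxiliary facts}\label{sec:aux}

Lemma~\ref{lem:response} is proved by induction on Weitz's tree, using the following inequality.

\begin{claim}\label{claim:numbers}
Let $k\le d$, and let $\xi_1,\dots,\xi_k\in[0,1]$ have sum $\Xi\le2$. If $0\le\xi\le1-\prod_i(1-\xi_i)$, then
\[
\frac\Xi2+4\sum_i\sqrt{\frac{\xi_i}{d-1}}\le K\sqrt\xi+15\sqrt{\Xi-\xi},
\]
with $K=6$. If $k\le d-1$, this holds with $K=4$.
\end{claim}

\begin{proof}
We have $\Xi/2\le0.71\sqrt\Xi$ and $\sqrt\Xi\le\sqrt\xi+\sqrt{\Xi-\xi}$. By Cauchy-Schwarz, the sum of square roots is at most $\sqrt{k\Xi/(d-1)}$. As $d/(d-1)\le3/2$, this proves the bound with $K=6$.

Now let $k\le d-1$. If some $\xi_i$ exceeds $0.99\,\Xi$, the sum of square roots is at most $\sqrt{\Xi/2}+\sqrt{\Xi/100}\le0.81\sqrt\Xi$. The left side is then at most $4\sqrt\Xi$.

Otherwise the indices can be split into two groups with sums $\Xi_1,\Xi_2\ge\Xi/100$. Put $y_j=\min\{\Xi_j,1\}\ge\Xi_j/2$. Then $\xi\le1-(1-y_1)(1-y_2)$, so $\Xi-\xi\ge y_1y_2\ge(\Xi/21)^2$. The left side is then at most $4\sqrt\Xi+11\sqrt{\Xi-\xi}$.
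\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
Use Weitz's unfolding at $x$. For a tree vertex $v$ entered by $e$, put $m=\tanh L_v$, $\ell_e=\phi_e(L_v)$ and
\[
\xi_v=1-\e^{-2|L_v|}=\frac{2|m|}{1+|m|},\qquad\xi_e=1-\e^{-2|\ell_e|}=\frac{2\theta_e|m|}{1+\theta_e|m|}.
\]
Then $\theta_e\xi_v\le\xi_e\le p_e$. With $q=(1+|m|)/2$ we have $\e^{2|\ell_e|}=(1+w_eq)/(1+w_e(1-q))$. So, at fixed $L_v$,
\begin{equation}\label{eq:partial}
\Big|\frac{\partial\ell_e}{\partial\log w_e}\Big|=\frac{\xi_e}{2(1+w_e(1-q))}\le\frac{\xi_e}2.
\end{equation}
We show by induction from the leaves that
\begin{equation}\label{eq:induct}
\dot\ell_e\le\frac{p_e-\xi_e}2+\gamma\Big(\frac{\xi_e}2+4\sqrt{\frac{\xi_e}{d-1}}\Big).
\end{equation}
At a pinned leaf $\xi_e=p_e$, and \eqref{eq:induct} follows from \eqref{eq:partial}.

Now let $v$ be a copy of a free vertex. Let $\xi_1,\dots,\xi_k$ belong to the edges to its children, and let $\Xi$ be their sum. The triangle inequality in \eqref{eq:recursion} gives $\xi_v\le1-\prod_i(1-\xi_i)$. By the hypothesis on $a$, the induction hypothesis and Claim~\ref{claim:numbers},
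\begin{align}
\dot L_v&\le1-\frac{p_e}2-\frac\Xi2-120\gamma^2+K\gamma\sqrt{\xi_v}+15\gamma\sqrt{\Xi-\xi_v}\label{eq:vertex1}\\
&\le1-\frac{p_e}2-\frac{\xi_v}2+K\gamma\sqrt{\xi_v}.\label{eq:vertex2}
\end{align}
The second line uses $15\gamma\sqrt y\le y/2+120\gamma^2$. Here $K=4$ unless $v$ is the root. At the root, $K=6$ and the term $p_e/2$ is absent.

Suppose $v$ is not the root, and write $\theta=\theta_e$. We have the identity
\[
\phi_e'(L_v)\Big(1-\frac{p_e}2-\frac{\xi_v}2\Big)
=\frac{\theta(1-m^2)}{1-\theta^2m^2}\cdot\frac{1-\theta|m|}{(1+\theta)(1+|m|)}
=\frac{\theta(1-|m|)}{(1+\theta)(1+\theta|m|)}=\frac{p_e-\xi_e}2.
\]
Also $\phi_e'(L_v)\sqrt{\xi_v}\le\theta\sqrt{\xi_v}\le\sqrt{\xi_e/(d-1)}$. Together with \eqref{eq:partial} and \eqref{eq:vertex2}, these prove \eqref{eq:induct}.

At the root, $\dot m_x=(1-m_x^2)\dot L_v$ and $1-\xi_v/2=1/(1+|m_x|)$, while $\xi_v\le2|m_x|$. So \eqref{eq:vertex2} proves (a).

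For (b), assume $\varsigma=+$ by symmetry, and take $a=\kappa$, $b=0$ and $\gamma=0$. By \eqref{eq:vertex1} at the root,
\[
\sum_z\kappa_z\Cov(\sigma_x,\sigma_z)\le(1-m_x^2)\Big(1-\frac\Xi2\Big)=(1+m_x)\,\frac{2-\Xi}{1+\e^{2L_v}}.
\]
The edge $e$ in the statement has $\xi_e=p_e$ and $\e^{2\ell_e}=1/(1-p_e)$. Therefore $(1-p_e)\e^{2L_v}$ is at least the product of $1-\xi_i$ over the other edges at the root, which is at least $1-\Xi+p_e$. Hence $(1-p_e)(1+\e^{2L_v})\ge2-\Xi$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pins}]
Let $a_z$ be the sum of $\beta_e$ over the edges from $z$ to vertices pinned to $-$. Adding the fields $a_z$ has the same effect as deleting these edges, and so it makes the magnetization at $x$ nonnegative. On Weitz's unfolding, let $\Delta_v\in[0,4]$ be the resulting increase in $L_v$. Then $\Delta_{\mathrm{root}}\ge-m_x\ge\eta$.

Let $\dot L_v$ refer to the perturbation $(a,0)$. At a copy $v$ of $z$, summing over the children that are not pinned, we have
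\[
\Delta_v\le a_z+\sum_e\theta_e\Phi(\Delta_{v_e}),\qquad\dot L_v\ge a_z+\frac18\sum_e\theta_e\dot L_{v_e}\ge0.
\]
Put $y_0=4$ and $y_{j+1}=\Phi(y_j)$, so that $y_j\downarrow0$. Since $\Phi$ is increasing and $1$-Lipschitz, induction on $j$ gives $\Delta_v\le y_j+8^j\dot L_v$ at all copies other than the root. Consequently,
\[
\eta\le\Delta_{\mathrm{root}}\le\tfrac32y_j+8^{j+1}\dot L_{\mathrm{root}}.
\]
Choose $j$ with $y_j\le\eta/3$. As $p_e\ge\beta_e$ and $1-m_x^2\ge1/8$, we get
\[
\Pi_x\ge\dot m_x\ge\dot L_{\mathrm{root}}/8\ge8^{-j-2}\eta/2.\qedhere
\]
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $d$ is fixed, constants may depend on $d$, and $\delta=1-(d-1)\tanh\beta$. We first find one slowly mixing graph in the critical window, and then take disjoint copies of it.

\begin{lemma}\label{lem:slow}
For every sufficiently large even $k$ and every $\delta\in[0,k^{-1/2}]$, there is a simple $d$-regular graph on $k$ vertices with $1-\lambda_2\le Ck^{-1/4}$.
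\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k$ be the largest even integer that is at most $\min\{n,\delta^{-2}\}$. If $k$ is large, let $G_0$ be the graph of Lemma~\ref{lem:slow}. Otherwise let $G_0$ be a perfect matching on $k$ vertices, for which $p/2\ge c$ is an eigenvalue. In both cases the dynamics on $G_0$ has an eigenvalue $\lambda\in(0,1)$ with $\log(1/\lambda)\le Ck^{-1/4}$.

Let $G$ consist of $N=\lfloor n/k\rfloor$ copies of $G_0$ together with isolated vertices. The copies evolve independently, so $\lambda$ is also an eigenvalue for $G$. Hence $\Trel$ and $\Tmix$ are both at least $ck^{1/4}$.

Scale the eigenfunction on $G_0$ so that $\max f=\|f\|_\infty=1$, and start each copy at a maximizer. The sum of $f$ over the copies has mean $N\lambda^t$ at time $t$ and mean $0$ under $\mu$. Its variance is at most $N$ in both cases. By Chebyshev's inequality, $\mathrm{tv}(t)\ge1/2$ as long as $N\lambda^{2t}\ge16$. Altogether $\Tmix\ge ck^{1/4}\log(2+N)$, which proves the theorem.
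\end{proof}

Like Miao \cite{Miao}, we use the configuration model and the total spin $M=\sum_x\sigma_x$. Give each of $k$ vertices $d$ half-edges, and let $G$ range over the perfect matchings of the half-edges. We sample the triple $(G,\sigma,F)$ with probability proportional to $w^{|F|}\Ind\{F\subseteq E(\sigma)\}$, and write $\Pr$ and $\Exp$ for this law.

Given $G$, the pair $(\sigma,F)$ has the Edwards-Sokal law. Given $F$, the remaining half-edges are matched uniformly. Loops affect neither spins nor clusters, so our earlier lemmas apply to the Gibbs distribution $\mu_G$.

Apply Lemma~\ref{lem:static}(a) to $\nu=\mu_G(\cdot\mid M\ge y)$, for which $\sum_xD_x^4\ge y^4/k^3$. This shows that for every $G$ and every $y>0$,
\begin{equation}\label{eq:quartic}
\mu_G(|M|\ge y)\le2\e^{-cy^4/k^3},\qquad\text{and so}\qquad\Exp\sum_K|K|^2=\Exp M^2\le Ck^{3/2}.
\end{equation}
Here and below, $K$ and $K'$ range over clusters, and $K_x$ is the cluster of $x$.

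\begin{claim}\label{claim:dirichlet}
$\Exp\sum_{K\ne K'}|K|^2|K'|^2\le Ck^{11/4}$.
\end{claim}

\begin{claim}\label{claim:variance}
$\Exp\big[\Var_{\mu_G}(M^2)\,\Ind\{G\text{ is simple}\}\big]\ge ck^3$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
The conditional variance of $M^2$ given $F$ is $2\sum_{K\ne K'}|K|^2|K'|^2$. By the two claims, for some simple $G$ the ratio in \eqref{eq:gap} with $f=M^2$ is at most $Ck^{-1/4}$.
\end{proof}

\subsection{Cluster sizes}

\begin{proof}[Proof of Claim~\ref{claim:dirichlet}]
Let $\partial(K)$ be the number of closed half-edges at $K$, and let $\partial=\sum_K\partial(K)$. Given $(G,\sigma)$, edges are closed independently, each with probability at least $1/3$. Apply Azuma's inequality to the set of all edges, and to the edges touching $K_x$ as they are explored one at a time. It shows that, outside an event of probability $Ck\e^{-ck^{1/4}}$,
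\begin{equation}\label{eq:boundary}
\partial\ge dk/4,\qquad\text{and}\qquad\partial(K)\ge|K|/4\ \text{ whenever }|K|>k^{1/4}.
\end{equation}
The exceptional event is negligible in all the estimates below.

We first bound the number $X_j$ of vertices $x$ with $|K_x|\ge j$. We use the coupling of Grimmett and Janson \cite{GrJ}. Let $\Gamma$ be a uniformly random subgraph of $F$ with all degrees even. Given $G$, the pair $(\Gamma,F)$ has weight proportional to $(w/2)^{|F|}\Ind\{\Gamma\subseteq F\}$. So we may write $F=\Gamma\cup F'$, where $F'$ is bond percolation on $G$ with parameter $\theta$, independent of $\Gamma$ given $G$.

An edge lies in $\Gamma$ with probability $1/2$ if it lies on an open cycle, and never otherwise. Closing such an edge divides the weight of $F$ by $w$. Hence $\Exp|\Gamma|$ is $w/2$ times the expected number of closed edges with both ends in one cluster. Given $F$, that number has mean $\sum_K\binom{\partial(K)}2/(\partial-1)$. By \eqref{eq:quartic} and \eqref{eq:boundary}, $\Exp|\Gamma|\le C\sqrt k$.

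Since $\theta\le1/(d-1)$, comparison with a critical branching process shows that the $F'$-cluster of a vertex has size at least $j$ with probability at most $Cj^{-1/2}$. If $|K_x|\ge j$, then the $F'$-cluster of $x$ either has size at least $j$, or is smaller and meets $\Gamma$. Therefore
\begin{equation}\label{eq:tail}
\Exp X_j\le Ckj^{-1/2}+C\sqrt j\;\Exp|\Gamma|\le Ckj^{-1/2}\qquad\text{for }1\le j\le\sqrt k.
\end{equation}

Now consider pairs of distinct clusters with $|K'|\le|K|$. Those with $|K'|\le k^{1/4}$ contribute at most $k^{5/4}\sum_K|K|^2$. Those with $|K|<\sqrt k$ contribute at most $k^{3/2}\sum_{j<\sqrt k}X_j$. By \eqref{eq:quartic} and \eqref{eq:tail}, both quantities have mean at most $Ck^{11/4}$.

For the remaining pairs, let $e(K,K')$ count the edges of $G$ between $K$ and $K'$. Given $F$, its mean is at least $\partial(K)\partial(K')/(dk)$, which is at least $c|K||K'|/k$ by \eqref{eq:boundary}. So their expected contribution is at most
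\begin{equation}\label{eq:remaining}
Ck\;\Exp\sum_{x:\,|K_x|\ge\sqrt k}\ \sum_{y\notin K_x}e(K_x,K_y).
\end{equation}
Given $G$ and $K_x$, the rest of the configuration has the Edwards-Sokal law on $G-K_x$. In that model $z\in K_y$ with probability $\Cov(\sigma_y,\sigma_z)$, and $z$ has at most $d\kappa_z$ edges to $K_x$. Lemma~\ref{lem:response}(a) with $\gamma=0$ thus shows that $e(K_x,K_y)$ has conditional mean at most $d$. By \eqref{eq:tail}, the quantity \eqref{eq:remaining} is at most $Ck^2\,\Exp X_{\sqrt k}\le Ck^{11/4}$.
\end{proof}

\subsection{Fluctuations of the total spin}

\begin{proof}[Proof of Claim~\ref{claim:variance}]
By \eqref{eq:quartic}, there is a constant $A$ such that $\mu_G(|M|\le Ak^{3/4})\ge1/2$ for every $G$. Hence $\Var_{\mu_G}(M^2)\ge ck^3\mu_G(M\ge2Ak^{3/4})$. So it suffices to prove
\begin{equation}\label{eq:planted}
\Pr\big[M\ge2Ak^{3/4}\text{ and }G\text{ is simple}\big]\ge c.
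\end{equation}

Let $b$ be the number of edges whose endpoints disagree. Put $k_\pm=(k\pm M)/2$ and $e_\pm=(dk_\pm-b)/2$. Counting matchings shows that a feasible pair $(M,b)$ has probability proportional to
\[
Z(M,b)=\binom k{k_+}\frac{(dk_+)!\,(dk_-)!}{b!\,e_+!\,e_-!}\Big(\frac{1+w}2\Big)^{dk/2-b}.
\]
Suppose $|M|\le3Ak^{3/4}$. We have
\[
\frac{Z(M,b+2)}{Z(M,b)}=\frac{(dk/2-b)^2-d^2M^2/4}{(1+w)^2(b+1)(b+2)}.
\]
The logarithm of this ratio decreases in $b$ at rate at least $c/k$. Since $w=w_c+O(k^{-1/2})$, it vanishes at $b_0+O(\sqrt k)$, where $b_0=\frac{d(d-2)}{4(d-1)}k$. So for a large constant $A'$,
\[
\Pr\big[|M|\le Ak^{3/4},\ |b-b_0|\le A'\sqrt k\,\big]\ge1/4.
\]

Fix $b$ with $|b-b_0|\le A'\sqrt k$. By Stirling's formula, $\log Z(M,b)$ equals a function of $b$ plus
\[
\frac{(d-1)M^2}{2k}-\frac{d^2M^2}{8(dk/2-b)}+O\Big(1+\frac{M^4}{k^3}\Big).
\]
The first two terms cancel at $b=b_0$, so the whole expression is $O(1)$ for $|M|\le3Ak^{3/4}$. The feasible values of $M$ in this range form an arithmetic progression with difference $2$ or $4$. It follows that
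\[
\Pr\big[2Ak^{3/4}\le M\le3Ak^{3/4},\ |b-b_0|\le A'\sqrt k\,\big]\ge c.
\]

On this event, condition on $\sigma$ and on the set of half-edges that lie in disagreeing edges. Then $G$ consists of three independent configuration models: one on the $+$ vertices, one on the $-$ vertices, and a bipartite one between them. Each has $\Theta(k)$ edges and degrees at most $d$. Such a configuration model, bipartite or not, is simple with probability bounded away from zero \cite{Janson}. This proves \eqref{eq:planted}.
\end{proof}

\end{document}
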